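\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The asymptotic chromatic number of high-dimensional hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Hadwiger--Nelson problem asymptotically in all hyperbolic spaces of sufficiently large dimension $n$. The number of colors needed to avoid monochromatic pairs at distance exactly $d$ is $(n-1+o(1))\,d/\log d$ as $d\to\infty$. No regularity is assumed of the color classes. The best previous lower bound, due to Voronov, had order $d/(\log d)^2$. The main step is a sharp estimate for the length of the intersection of a color class with a vertical geodesic. Its proof adapts a counting argument on regular trees, and combines it with Fourier analysis on horospheres and the structure of sets of doubling less than four.
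\end{abstract}

\maketitle

\section{Introduction}

Let $\Hy^n$ be the real hyperbolic space of dimension $n$ and curvature $-1$. For $d>0$, the chromatic number $\chi(\Hy^n,d)$ is the least number of colors in a coloring of $\Hy^n$ in which points at distance exactly $d$ receive different colors. Such a coloring is called \emph{proper}. In Euclidean space, finding this number is the Hadwiger--Nelson problem. Hyperbolic space has no homotheties, so here the answer is a function of $d$.

Kahle \cite{Ka} asked how this function behaves for $n=2$, and in particular whether it is bounded. Kloeckner \cite{Kl} and Parlier and Petit \cite{PP} gave upper bounds linear in $d$. DeCorte and Golubev \cite{DG} showed that measurable colorings need six colors when $d$ is large, and asked for lower bounds in higher dimensions. For regular trees and even $d$, Bousquet, Esperet, Harutyunyan and de Joannis de Verclos \cite{BEHJ} found the order $d/\log d$, with a factor $8$ between their bounds. Recently Voronov \cite{Vo} proved that
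\[
\Big(\frac{\log 2}{8}-o(1)\Big)\frac{d}{(\log d)^2}\le \chi(\Hy^2,d)\le (1+o(1))\frac{d}{\log d}.
\]
Since $\Hy^2\subset\Hy^n$, his lower bound holds in every dimension. To our knowledge, nothing better was known for any fixed $n$ as $d\to\infty$.

\subsection{The asymptotic formula}
In high dimensions we determine both the order of growth and the leading constant.

\begin{thm}\label{main}
There is an absolute constant $n_0$ such that, for every $n\ge n_0$,
\[
\chi(\Hy^n,d)=(n-1+o(1))\,\frac{d}{\log d}\qquad(d\to\infty).
\]
The same formula holds if the color classes are required to be measurable, or Borel.
\end{thm}

\begin{rem}
We have not computed $n_0$. The upper bound holds for all $n\ge2$, but our lower bound needs the dimension to be large. We make no claim about the leading constant for $n<n_0$.
\end{rem}

\subsection{Color classes along vertical geodesics}
Put $m=n-1$. In the upper half-space $\{(x,y):x\in\R^m,\ y>0\}$ we replace $y$ by the \emph{level} $s=\log(2y\sinh(d/2))$. By the distance formula, two points $(x,s)$, $(x',s')$ with $|s-s'|<d$ are at distance $d$ exactly when $\log|x-x'|$ equals
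\begin{equation}\label{rho}
\rho(s,s')=\frac{s+s'}2+\frac12\log\Big(1-\frac{\sinh^2((s-s')/2)}{\sinh^2(d/2)}\Big).
\end{equation}
Let $N=d-\sqrt d$. For $s,s'\in[0,N]$ the last term is $O(e^{-\sqrt d})$.

Let $\sigma_u$ be the uniform probability measure on the sphere $|x|=e^u$ in $\R^m$. For a measurable set $E\subset\R^m\times[0,N]$ write
\[
E_s=\{x:(x,s)\in E\},\qquad S(x)=\{s:(x,s)\in E\}.
\]
We call $E$ \emph{almost independent} if, for almost every $(s,s')$,
\begin{equation}\label{ind}
\int_{E_{s'}}\sigma_{\rho(s,s')}*\one_{E_s}=0 .
\end{equation}
A \emph{cube of scale $u$} is a dyadic cube with side in $(e^u/2,e^u]$. The lower bound in Theorem \ref{main} comes from the following estimate.

\begin{thm}\label{column}
Let $m\ge n_0-1$, $0<\eps<1/10$, and $L=\lceil(1+3\eps)m^{-1}\log d\rceil$. Let $d$ be large in terms of $m$ and $\eps$, and let $I_0$ be a cube of scale $2d$. If $E\subset I_0\times[0,N]$ is almost independent, then for almost every $s_0$,
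\[
\big|\{x\in E_{s_0}:\ |S(x)\cap[0,s_0]|\ge L\}\big|\le L^{-1}|E_{s_0}|+d^{-1-\eps}|I_0| .
\]
\end{thm}

\subsubsection*{About the proof of Theorem \ref{column}}
As in the tree argument of \cite{BEHJ}, two levels $s,s'$ interact at the scale $(s+s')/2$. Suppose that $S(x)=S$ for all $x$ in a set $X$. Then the logarithms of the distances in $X$ essentially avoid $D=(S+S)/2$, and we want $X$ to have density at most $e^{-m|S|}$. This is easy when $S$ is an interval. For a general $D$, however, the density can be as large as $e^{-m|D|/2}$ (Example \ref{lattice}).

The missing factor $2$ is additive in nature. Unless $S$ has density above $1/2$ in a long interval, $|D|$ is at least about $2|S|$, a phenomenon studied by Eberhard, Green and Manners \cite{EGM}. A linear programming bound in the style of \cite{OV} then gives the exponent $m-O(1)$, and we use the large dimension to remove the $O(1)$. Finally, $S(x)$ varies with $x$. We show that a small sample of $S(x)$ is enough, and that this sample can be described at a cost $e^{o(L)}$ before it is needed.

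\subsection{Organization of the paper}
Section \ref{geo} contains the estimates on horospheres. The two theorems are proved in Section \ref{proofs}. Section \ref{examples} gives the coloring that attains the upper bound, and an example. The passage from arbitrary colorings to measurable ones is in Appendix \ref{transfer}. The coloring and the appendix extend Voronov's planar arguments \cite{Vo} to higher dimensions.

\section{Geometric results}\label{geo}

Throughout, $m$ exceeds a large absolute constant. Implicit constants may depend on $m$ unless they are called absolute.

\subsection{Spherical means and random columns}
Let $P_u$ be the operator that averages over the cubes of scale $u$. Put $M_vg=\sup_{|u-v|\le1}|\sigma_u*g|$, and write
\[
\widehat{\sigma_0}(\xi)=\Omega(|\xi|),\qquad \Omega(r)=c_m r^{1-m/2}J_{m/2-1}(r).
\]

\begin{lem}\label{smooth}
For $g\in L^2(\R^m)$ we have $\|M_vg\|_2\lesssim\|g\|_2$, and
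\[
\|M_v(g-P_ug)\|_2\lesssim e^{u-v}\|g\|_2,\qquad \|(\sigma_u-\sigma_{u'})*g\|_2\lesssim|u-u'|\,\|g\|_2 .
\]
\end{lem}

\begin{proof}
For $m\ge5$ we have $|\Omega(r)|+r|\Omega'(r)|\lesssim(1+r)^{-1}$, which gives the last estimate. Bounding the supremum in $u$ by the $L^2$ norms of the function and of its derivative, we get $\|M_vg\|_2\lesssim\|(1+e^v|\xi|)^{-1}\hat g\|_2$. It remains to use the dual form of the Poincar\'e inequality $\|\psi-P_u\psi\|_2\lesssim e^u\|\nabla\psi\|_2$.
\end{proof}

A \emph{random column} is a pair $(x,S)$, where $x$ is a random point of $\R^m$ with bounded density and $S$ is a random measurable subset of a bounded interval. We always denote by $(x',S')$ an independent copy, and put $\la=\log|x-x'|$. The \emph{conflict} of the column is
\[
\cC=\Ex\,|S\cap(2\la-S')| .
\]
Define $q_s$ by $q_s(y)\,dy=\Pb(x\in dy,\ s\in S)$. Polar coordinates give
\begin{equation}\label{polar}
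\iint\langle\sigma_{(s+s')/2}*q_s,q_{s'}\rangle\,ds\,ds'=c_m'\,\Ex\big[e^{-m\la}|S\cap(2\la-S')|\big].
\end{equation}
In the setting of Theorem \ref{column}, suppose that $x$ lies in a cube $I$ and has density at most $e^{2mL}/|I|$, and that $S\subset S(x)$. Then \eqref{rho}, \eqref{ind}, \eqref{polar} and Lemma \ref{smooth} show that
\begin{equation}\label{tiny}
\cC\le e^{-\sqrt d/2}.
\end{equation}

\subsection{Three results on sets with missing distances}
Put
\[
f(g)=\log\Big(1+\frac{m-3}{4}\,(1-e^{-2g})\Big).
\]
The \emph{value} of a finite set $\Lambda=\{u_1<\dots<u_k\}$ is $\val(\Lambda)=\sum_i f(u_i-u_{i-1})$, where $u_0=-\infty$.

\begin{prop}\label{LP}
There is a nonnegative measure $w=\sum_iw_i\sigma_{u_i}$ of mass $e^{\val(\Lambda)}-1$ such that
\[
\hat w\ge-1,\qquad |\hat w(\xi)|\lesssim(e^{u_1}|\xi|)^{-(m-1)/2}.
\]
Moreover, if $(\ell,\alpha)$ is $(1,\frac12\log m)$ or $(\frac1m,\frac m3)$, then
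\begin{equation}\label{valbound}
\val(\Lambda)\ge\Big(\frac m2-2-\alpha\Big)\big|\Lambda+[0,m^{-2}]\big|+\alpha\big|\Lambda+[0,\ell]\big| .
\end{equation}
\end{prop}

\begin{proof}
Let $\beta=(m-3)/2$ and
\[
\Phi(t)=-\int_0^tr^{\beta}\Omega'(r)\,dr=c_m\int_0^tr^{-1/2}J_{m/2}(r)\,dr .
\]
The recurrence $J_\mu'=\mu J_\mu/r-J_{\mu+1}$ gives
\[
(\beta+2)\Phi(t)-t\Phi'(t)=c_m\int_0^t r^{1/2}J_{m/2+1}(r)\,dr .
\]
This is nonnegative, because for $\mu\ge1/2$ the successive arches of $r^{1/2}J_\mu(r)$ have nonincreasing areas \cite{Mak}. Hence $\Phi(t)t^{-\beta-2}$ decreases to $0$, and $\Phi\ge0$.

Let $V_0=1$, $V_i=V_{i-1}e^{f(u_i-u_{i-1})}$ and $w_i=V_i-V_{i-1}$. Fix $\xi\ne0$ and put $t_i=e^{u_i}|\xi|$, $t_0=0$, $t_{k+1}=\infty$. Let $U(t)=V_it^{-\beta}$ on $[t_i,t_{i+1})$. Integrating by parts twice, we get
\[
1+\hat w(\xi)=\int_0^\infty U\,d\Phi=-\int_0^\infty\Phi\,dU .
\]
The interval $(t_{i-1},t_i)$ contributes
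\[
\beta V_{i-1}\int_{t_{i-1}}^{t_i}\Phi(t)\,t^{-\beta-1}dt\ge\frac\beta2V_{i-1}\Phi(t_i)\,t_i^{-\beta}\Big(1-\frac{t_{i-1}^2}{t_i^2}\Big)=w_i\Phi(t_i)\,t_i^{-\beta},
\]
which compensates for the jump of $U$ at $t_i$. Thus $\hat w\ge-1$. Since $f(g)\le\beta g$, we have $V_i\lesssim e^{\beta(u_i-u_1)}$. The decay of $\hat w$ follows from $|\Omega(r)|\lesssim r^{-(m-1)/2}$ by partial summation.

For \eqref{valbound} it is enough to check that
\[
f(g)\ge(m/2-2-\alpha)\min(g,m^{-2})+\alpha\min(g,\ell).
\]
As $f$ is increasing and concave, only $g=m^{-2}$ and $g=\ell$ matter. For large $m$ we have $m^2f(m^{-2})\ge m/2-2$, $f(1/m)\ge0.4$ and $f(1)\ge\log m-2$.
\end{proof}

Let $X^{(u)}$ be the closed $e^u$-neighborhood of $X\subset\R^m$. The \emph{log-distances} of $X$ are the numbers $\log|x-x'|$ with $x\ne x'$ in $X$.

\begin{lem}\label{cover}
Let $X$ be finite and $a<b$. Suppose that every subset of $X$ with all its log-distances in $(a,b]$ has at most $\nu$ points. Then
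\[
|X^{(a)}|\le\nu\,(8e^{a-b})^m\,|X^{(b)}| .
\]
\end{lem}

\begin{proof}
Take a maximal subset with distances greater than $e^b/2$, say with $k$ points. Then $X^{(b)}$ contains $k$ disjoint balls of radius $e^b/4$. A maximal subset with distances greater than $e^a$ has at most $\nu k$ points, and the balls of radius $2e^a$ around them cover $X^{(a)}$.
\end{proof}

The next lemma is a standard rank argument; compare \cite{Al}.

\begin{lem}\label{few}
For every $k$ there is $\delta(k)>0$ such that the following holds when $m$ is large in terms of $k$. If the log-distances of $X\subset\R^m$ lie in an interval of length $100$, and within $\delta(k)$ of a set of $k$ numbers, then $X$ has at most $e^m$ points.
\end{lem}

\begin{proof}
We may assume that the interval is $[-100,0]$ and that the numbers $u_i$ lie in $[-101,1]$. Let $p(t)=\prod_i(1-te^{-2u_i})$. If $\delta(k)$ is small, then $|p(|x-x'|^2)|\le e^{-100k}$ for $x\neq x'$ in $X$. Put $r=\lceil m/(100k)\rceil$. The matrix $p(|x-x'|^2)^r$ has unit diagonal, and its other entries have modulus at most $e^{-m}$. So its principal submatrices of order at most $e^m$ are invertible. Its columns are polynomials of degree at most $kr$ in the $m+1$ variables $(x,|x|^2)$. Hence its rank is at most $\binom{m+1+kr}{kr}\le e^{m/2}$.
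\end{proof}

\section{Proof of the main results}\label{proofs}

We begin with an arithmetical lemma, which uses three known results on finite sets $A\subset\Z$.

\begin{itemize}
\item (Shao \cite{Sh}.) For $K\ge1$ and $\eps'>0$ there is $\delta>0$ with the following property. If the sums of at least $(1-\delta)|A|^2$ pairs in $A\times A$ lie in a set $W$ with $|W|\le K|A|$, then some $A^*\subset A$ satisfies $|A^*|\ge(1-\eps')|A|$ and $|A^*+A^*|\le|W|+\eps'|A|$.
\item (Freiman--Bilu, in the form of Green and Tao \cite{GT}.) If $|A+A|\le(4-\delta)|A|$, then $A$ is covered by $O_\delta(1)$ translates of an arithmetic progression with at most $|A|$ terms.
\item (Mann \cite{Man}.) If $0\in A$, $\theta\le1/2$, and $|A\cap[1,k]|\ge\theta k$ for $1\le k\le k_1$, then $|(A+A)\cap[1,k_1]|\ge2\theta k_1$.
\end{itemize}
The use of small random samples to capture a sumset follows \cite{BLT,FLPZ}.

Put $\eta=m^{-4}$. A \emph{cell} is an interval $[j\eta,(j+1)\eta)$ with $j\in\Z$. Below, $h$ is an integer tending to infinity.

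\begin{lem}\label{sums}
Let $F$ be a union of cells with $|F|\asymp h$. Each of the following can be achieved by $D=(Q+Q)/2$, where $Q\subset F$ is a union of at most $h^{3/4}$ cells.
\begin{enumerate}
\item[(i)] $|D|\ge|F|-o(h)$.
\item[(ii)] $|D|\ge(2-m^{-2})|F|$, provided that no interval of length $|F|$ contains more than $\delta_m|F|$ of $F$. Here $\delta_m>0$ depends only on $m$.
\item[(iii)] $|D|\ge\min(1,2\theta)h-o(h)$, provided that $F\subset[-h,0]$ and that $|F\cap J|\ge\theta|J|-o(h)$ uniformly over the intervals $J\subset[-h,0]$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a large integer $r$, then a small $\eps'>0$ and a large $K$. Divide each cell into $r$ equal parts, and let $A\subset\Z$ index the parts contained in $F$. If $B\subset A$, and $Q$ is the union of the cells containing a part indexed by $B$, then $|D|\ge\eta|B+B|/(2r)$.

Form $B$ by keeping each element of $A$ independently with probability $|A|^{-1/3}$. Then $|B|\le2|A|^{2/3}$ except with exponentially small probability. A sum with $\nu$ representations lies in $B+B$ with probability at least $1-\exp(-\nu|A|^{-2/3}/2)$. Let $\delta$ be given by Shao's theorem. If the sums with $\nu\le|A|^{3/4}$ account for more than $\delta|A|^2$ pairs, then $\Ex|B+B|\gtrsim\delta|A|^{5/4}$. If not, we use the fact that $B+B$ contains all the other sums with probability $1-o(1)$. So we can choose $B$ with $|B+B|\ge K|A|$, in which case we are done, or with
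\[
|B+B|\ge|A^*+A^*|-\eps'|A|\quad\text{for some }A^*\subset A\text{ with } |A^*|\ge(1-\eps')|A| .
\]

Part (i) follows from $|A^*+A^*|\ge2|A^*|-1$.

For (ii), suppose that $|A^*+A^*|\le(4-m^{-2})|A^*|$. Then $A^*$ is covered by $C_m$ translates of a progression with at most $|A|$ terms. Take $r>C_m$ and $\eps'<1/(10rm^2)$. The set $A^*$ contains $r$ consecutive integers, so the common difference is at most $r$. Hence half of $F$ is covered by $C_mr$ intervals of length $|F|$, which is impossible if $\delta_m$ is small. Thus $|B+B|\ge(4-2m^{-2})|A|$.

For (iii), regard $A$ as a subset of $[1,k_1]$, where $k_1=rh/\eta$. Let $A^-=A^*\cap(A^*+1)$ and $0<\theta'<\min(\theta(1-1/r),1/2)$. Choose $k_0\in[0,k_1]$ minimizing $|A^-\cap[1,k]|-\theta'k$. The density hypothesis gives $k_0=O_{\theta'}(\eps'k_1)$. By minimality, $|A^-\cap(k_0,k_0+k]|\ge\theta'k$ for $k\le k_1-k_0$. In particular $k_0+1\in A^-$, so $k_0\in A^*$. By Mann's theorem, $A^*+A^*$ has at least $2\theta'(k_1-k_0)$ elements not exceeding $k_1+k_0$. Adding the symmetric estimate from the right end, we get $|A^*+A^*|\ge(4\theta'-O_{\theta'}(\eps'))k_1$. Now let $\eps'\to0$, let $\theta'$ increase to its bound, and let $r\to\infty$.
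\end{proof}

\subsection{Pins and blocks}\label{pb}
We describe two ways of sampling a set $S\subset\R$. Let $T$ be the union of the cells that contain at least $h^{-7}$ of $S$, and assume that $|S\setminus T|=o(h)$. Put
\[
\osc_\ell(s)=\frac1\ell\int_0^\ell|\one_S(s)-\one_S(s-v)|\,dv .
\]
For $0\le v\le\ell\le1$, the set $T+[0,\ell]$ contains all but $o(h)$ of $S\cup(S+v)$. Hence, for every interval $J$,
\begin{equation}\label{thick}
|(T+[0,\ell])\cap J|\ge|S\cap J|+\frac12\int_J\osc_\ell-o(h).
\end{equation}

\emph{Pins.} Let $(\ell,\alpha)$ be as in Proposition \ref{LP}. Let $Q_0\subset T+[0,m^{-2}]$ and $Q_1\subset T+[0,\ell]$ be unions of at most $h^{3/4}$ cells, and put $D_i=(Q_i+Q_i)/2$. We can select at most $2h^{3/4}$ cells of $T$ whose union can replace $T$ in these two inclusions. Take any one point, called a \emph{pin}, in each selected cell. Let $\Lambda$ be the set of midpoints of pairs of distinct pins. Apart from a set of measure $O(h^{3/4})$, we have $D_1\subset\Lambda+[-\eta,\ell+\eta]$, and similarly for $D_0$. So \eqref{valbound} gives
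\begin{equation}\label{pins}
\val(\Lambda)\ge(1-3m^{-2})\Big[\Big(\frac m2-2-\alpha\Big)|D_0|+\alpha|D_1|\Big]-o(h).
\end{equation}
This remains true if the points of $\Lambda$ are moved by $o(1)$.

\emph{Blocks.} A \emph{block} is an interval $B=[100j,100j+100)$ with $j\in\Z$. It is \emph{full} if $|S\cap B|\ge99$. If $B$ is not full, then
\begin{equation}\label{notfull}
|S\cap B|\le\frac12\iint_{B\times B}|\one_S(s)-\one_S(s')|\,ds\,ds'\le10^4\int_B\osc_1 ,
\end{equation}
as one sees by dividing $[s,s']$ into $100$ equal steps. Given a set $Q$ covered by full blocks, take the blocks that meet $Q$. Let $\Delta$ be the union of the intervals $[c-45,c+45]$, where $c$ runs over the midpoints of pairs of their centers, equal centers allowed. We define $\val(\Delta)=0.9\,m|\Delta|$, so that
\begin{equation}\label{blocks}
\val(\Delta)\ge0.81\,m\,|(Q+Q)/2| .
\end{equation}
If these blocks are full for both $S$ and $S'$, then
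\begin{equation}\label{steinhaus}
|S\cap(2u-S')|\ge8\qquad(u\in\Delta).
\end{equation}
If a finite set $X$ has no log-distance in $\Delta$, we may apply Lemma \ref{cover} with $\nu=1$ to each component of $\Delta$. Since the components have length at least $90$, this gives
\begin{equation}\label{holes}
|X^{(\min\Delta)}|\le\tfrac12e^{-\val(\Delta)}|X^{(\max\Delta)}| .
\end{equation}

\subsection{Columns in a short interval}
We first treat columns that are homogeneous at large scales.

\begin{lem}\label{local}
Fix $0<\theta\le1/2$ and $\gamma,\omega_1,\omega_{1/m}\ge0$. Suppose that, as $h\to\infty$, there are random columns with $|x|=O(1)$ and $S\subset[-h,h]$ such that:
\begin{enumerate}
\item[(a)] $\Pb(|x-y|\le r)\le e^{o(h)}r^{m-\gamma}$ for all $y$ and all $r\le1$;
\item[(b)] $\cC\le e^{-Kh}$, where $K\to\infty$;
\item[(c)] uniformly in $S$ and in the interval $J\subset[-h,h]$,
\[
|S\cap J|=\theta|J|+o(h),\qquad\int_J\osc_\ell=\omega_\ell|J|+o(h)\quad(\ell=1,\ 1/m).
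\]
\end{enumerate}
Then $\gamma\ge m\theta$.
\end{lem}

\begin{proof}
Assume that $\gamma<m\theta$. Conditioning on an event of probability $e^{-o(h)}$ preserves the hypotheses. By (a),
\begin{equation}\label{energy}
\Ex|x-x'|^{\gamma'-m}\le e^{o(h)}\qquad(\gamma<\gamma'<m).
\end{equation}

We also record a sampling argument. Condition on an event of probability at least $e^{-Ch-o(h)}$, and let $0<c\le1$. Take $e^{(m-\gamma)ch-Ch-o(h)}$ independent copies of the column, and at least one. By (a), for a suitable $o(h)$ term, most of the sampled points are more than $2e^{-ch}$ away from all the others. Using also (b), we obtain a finite set $X$ with
\begin{equation}\label{sample}
|X^{(-ch)}|\ge e^{-\gamma ch-Ch-o(h)},\qquad|X^{(0)}|\lesssim1,
\end{equation}
such that $|S\cap(2\la-S')|\le1$ for every pair of distinct samples.

\smallskip
\emph{Step 1: $\omega_1>10^{-6}\theta$.}
Otherwise, by \eqref{notfull}, the union of the full blocks in $[-h,0]$ satisfies the hypothesis of Lemma \ref{sums}(iii) with density $0.99\,\theta$. There are $e^{o(h)}$ possibilities for the resulting set $Q$, and we condition on the most likely one. By \eqref{blocks}, $\val(\Delta)\ge m\theta h$. Take $X$ as in \eqref{sample}, with $c=1$ and $C=0$. By \eqref{steinhaus} it has no log-distance in $\Delta$, and \eqref{holes} gives $\gamma\ge m\theta$.

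\smallskip
\emph{Step 2: if $\theta\le\frac12-\frac5m$, then $\alpha\min(1-2\theta,\omega_\ell)<6\theta$ for both pairs $(\ell,\alpha)$.}
Suppose that this fails for one pair. By \eqref{thick} and Lemma \ref{sums}(iii), we can take
\[
|D_0|\ge2\theta h-o(h),\qquad|D_1|\ge\min(1,2\theta+\omega_\ell)h-o(h).
\]
Condition on the selected cells, at a cost $e^{o(h)}$. For any choice of pins we have $\Lambda\subset[-h-1,0]$, and \eqref{pins} gives $\val(\Lambda)\ge m\theta h$.

Choose the pins independently and uniformly in their cells. The event that $S$ contains all of them has probability $e^{-o(h)}$. By \eqref{polar} and (b), the sum of $\langle\sigma_{(p+p')/2}*q_p,q_{p'}\rangle$ over the pairs of distinct pins has mean at most $e^{-(K-O(1))h}$. We can therefore fix pins for which both estimates hold, and condition on this event. The new density $q$ of $x$ satisfies $\langle\sigma_u*q,q\rangle\le e^{-Kh/2}$ for all $u\in\Lambda$.

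Let $w$ be given by Proposition \ref{LP}. Its mass is $e^{O(h)}$, so $\int\hat w|\hat q|^2=o(1)$. A fixed neighborhood of $\xi=0$ contributes $\gtrsim e^{\val(\Lambda)}$ to this integral. Take $\gamma<\gamma'<m\theta$. Since $\gamma'<(m-1)/2$, we have $\hat w(\xi)\ge-O\big((e^{-h}|\xi|)^{-\gamma'}\big)$ everywhere. By \eqref{energy},
\[
e^{m\theta h}\le e^{\val(\Lambda)}\lesssim1+e^{\gamma'h}\int|\hat q(\xi)|^2|\xi|^{-\gamma'}d\xi\le e^{\gamma'h+o(h)},
\]
which is a contradiction.

\smallskip
\emph{Step 3: $\omega_{1/m}\le C_0/m$, with $C_0$ absolute.}
If $\theta\le\frac12-\frac5m$, this follows from Step 2. Otherwise we use an eigenvalue bound of Hoffman type. Choose $\gamma'=(\frac12-\zeta)m$ in $(\gamma,m\theta)$, with $0<\zeta\le5/m$. Put $W=|x-x'|^{\gamma'-m}$, and write $\one_S=\theta\one_{[-h,h]}+g$. Then $\int g=o(h)$, and
\[
|S\cap(2\la-S')|=2h\theta^2+g*g'(2\la)+O(|\la|)+o(h).
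\]
We have $\Ex W\gtrsim1$, and (a) gives $\Ex[W|\la|]=o(h)\Ex W$. The left side vanishes when $\la<-h$. So (b) implies
\begin{equation}\label{hoff}
\big|\Ex[W\,g*g'(2\la)]\big|\ge(2\theta^2-o(1))\,h\,\Ex W .
\end{equation}

Now $g*g'(2\la)=\frac1{2\pi}\int\hat g(\tau)\hat g'(\tau)|x-x'|^{2i\tau}d\tau$. For $0<\operatorname{Re}z<m$, the Fourier transform of $|x|^{z-m}$ is $k(z)|\xi|^{-z}$, where $k(z)=\pi^{m/2}2^z\Gamma(\frac z2)/\Gamma(\frac{m-z}2)$. Put $R(\tau)=|k(\gamma'+2i\tau)|/k(\gamma')$. Apply Plancherel's theorem and the Cauchy--Schwarz inequality to the complex measure $\Ex[\hat g(\tau)\delta_x]$. This gives
\[
\big|\Ex[W|x-x'|^{2i\tau}\hat g\,\hat g']\big|\le R(\tau)\,\Ex[W\hat g\,\overline{\hat g'}]\le R(\tau)\,\Ex[W|\hat g|^2].
\]
By \eqref{hoff}, some value of $S$ satisfies
\begin{equation}\label{hoff2}
\frac1{2\pi}\int R(\tau)|\hat g(\tau)|^2d\tau\ge(2\theta^2-o(1))h .
\end{equation}

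For $\psi=\Gamma'/\Gamma$ and $y>0$ we have
\[
\operatorname{Re}\psi(y+i\tau)-\psi(y)=\sum_{j\ge0}\frac{\tau^2}{(j+y)((j+y)^2+\tau^2)}\ge\frac12\log\Big(1+\frac{\tau^2}{y^2}\Big).
\]
Integrating over $\gamma'/2\le y\le(m-\gamma')/2$, we get $R(\tau)\le(1+\tau^2/m^2)^{-\zeta m/2}$. Since $\zeta m\le5$, there is an absolute $c_0>0$ such that
\[
1-R(\tau)\ge c_0\zeta m\cdot m\int_0^{1/m}|1-e^{i\tau v}|^2dv .
\]
Also $\|g\|_2^2=2h\theta(1-\theta)+o(h)$. Hence \eqref{hoff2} and (c) give
\[
\theta^2\le\theta(1-\theta)-c_0\zeta m\,\omega_{1/m}.
\]
As $\theta(1-2\theta)\le\zeta$, we conclude that $\omega_{1/m}\le1/(c_0m)$.

\smallskip
\emph{Step 4.} In this step the constants in $O(c)$ and $O(ch)$ are absolute. Let $c>0$ be a small absolute constant. Steps 1 and 2, with $\ell=1$, show that $\theta>\frac12-c$ when $m$ is large.

The function $\omega_S(v)=|S\triangle(S+v)|/(2h)$ is even and subadditive. So its maximum on $[0,1/m]$ is at most three times its mean there. By Steps 1 and 3,
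\begin{equation}\label{modulus}
\omega_S(v)\le4C_0(v+1/m)\quad(v\ge0),\qquad\max_{[0,1]}\omega_S\ge10^{-7}.
\end{equation}
The first bound shows that $S$ differs in measure $O(ch)$ from a union of intervals of the grid $c\Z$. Condition on the most likely union, which has probability at least $e^{-2h/c}$. Now all values of $S$ are within $O(ch)$ of one value $S_0$. Take $X$ as in \eqref{sample}, with $C=2/c$.

Let $u\in[-ch,0]$ be a log-distance of $X$. Then $|S_0\cap(2u-S_0)|=O(ch)$. Since $|S_0|\ge h-O(ch)$, the set $2u-S_0$ differs from $[-h,h]\setminus S_0$ in measure $O(ch)$. If $u'\ne u$ is another such log-distance and $v=2|u-u'|$, it follows that $\omega_{S_0}(v)=O(c)$. By subadditivity and \eqref{modulus},
\[
10^{-7}\le O(c)/v+4C_0(v+1/m).
\]
So either $v=O(c)$, or $v$ exceeds a positive absolute constant. Therefore, in each subinterval of $[-ch,0]$ of length $100$, the log-distances of $X$ are within $O(c)$ of $k$ numbers, where $k$ is absolute and independent of $c$. Fix $c$ so small that Lemma \ref{few} applies. Lemma \ref{cover}, with $\nu=e^m$, then gives $|X^{(-ch)}|\lesssim e^{-0.9mch}$. Comparing with \eqref{sample}, we get $0.9\,mc\le\gamma c+2/c$. This is false for large $m$, because $\gamma<m/2$.
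\end{proof}

\begin{prop}\label{dense}
Let $L\to\infty$, let $0\le b-a=O(L)$, and let $I$ be a cube of scale $b$. Consider a random column with $x\in I$, density $q\le e^{2mL}/|I|$, and conflict $\cC\le e^{-L^2}$. If always $S\subset[a,b]$ and $|S|\ge M$, then
\[
|I|\,\|P_{a-5L}\,q\|_\infty\ge e^{mM-o(L)} .
\]
\end{prop}

\begin{proof}
It is enough to prove the estimate along a subsequence of any given sequence. Cut $[a,b+1]$ into intervals of length $\sqrt L$. Condition on the integer parts of the integrals of $\one_S$, $\osc_1$ and $\osc_{1/m}$ over each of them. This costs $e^{o(L)}$. In the variable $y=(s-b)/L$, we may then assume that these three functions converge weakly, uniformly in $S$, to $\theta(y)$, $\omega_1(y)$ and $\omega_{1/m}(y)$. We may also assume that $(a-b)/L\to y_0$.

Let $Z(u)=\log(|I|\,\|P_uq\|_\infty)$ for $u\le b$, and $Z(u)=0$ for $u>b$. Along a subsequence, $Z(b+Ly)/L$ converges locally uniformly to a nonincreasing $m$-Lipschitz function $z$ with $0\le z\le2m$. We must prove that
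\begin{equation}\label{goal}
z(y_0-5)\ge m\int\theta .
\end{equation}
To \emph{localize at $y\le0$} will mean to condition on a cube of scale $b+Ly$ of largest probability. This probability is $e^{-O(L)}$, so afterwards $\cC\le e^{-L^2/2}$.

Let $H$ be the set of $y$ such that $\theta(y+v)+\theta(y-v)>1$ on a set of $v$ of positive measure. We claim that $z'=-m$ near each $y\in H$. Indeed, there is a closed interval $[y_1,y_2]$ with $y$ in its interior such that $|S\cap(2\la-S')|\gtrsim L$ whenever $(\la-b)/L$ is in a neighborhood of $[y_1,y_2]$. Localize at $y_2$. Then $\la\le b+Ly_1$ with probability $1-o(1)$, so one ball of radius $e^{b+Ly_1}$ carries half of the mass. This gives $z(y_1)-z(y_2)=m(y_2-y_1)$, and the claim follows.

Put $\phi(y)=z(y)+my/2$, and let $U=\{y:\phi(y)<\sup_{y'<y}\phi(y')\}$. On a component $(y_1,y_2)$ of $U$ we have $\phi<\phi(y_1)=\phi(y_2)$. In particular $y_2-y_1\le4$. Thus \eqref{goal} follows from the next two assertions.

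\smallskip
\emph{On each component of $U$ we have $m\int_{y_1}^{y_2}\theta\le z(y_1)-z(y_2)$.}
Let $y^*$ be the largest $y\in[y_1,y_2]$ with $\int_{y_1}^y\theta\le(y-y_1)/2$. We need $y^*=y_2$. If this fails, some $y\in(y^*,(y^*+y_2)/2]$ lies outside $H$. Otherwise $\phi'=-m/2$ on more than half of $[y^*,y_2]$, and $\phi'\le m/2$ would give $\phi(y_2)<\phi(y^*)$. Since $y\notin H$, the mean of $\theta$ on $[y^*,2y-y^*]$ is at most $1/2$. This contradicts the choice of $y^*$.

\smallskip
\emph{For almost every $y\notin U$ we have $m\theta(y)\le-z'(y)$.}
We may assume that $y\in(y_0,0)$ is a Lebesgue point of $\theta$, $\omega_1$ and $\omega_{1/m}$, that $\gamma=-z'(y)$ exists, and that $y$ is not an endpoint of a component of $U$. Since $H\subset U$, we have $\theta(y)\le1/2$. Suppose that $\gamma<m\theta(y)$. Then $\phi'(y)>0$, and $\phi(y')<\phi(y)$ for every $y'<y$. As $z$ is bounded, there is a small $\delta>0$ with
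\[
z(y-v)-z(y)\le(m/2-2\delta)v\qquad(v\ge0).
\]

Let $h=o(L)$ and $K\to\infty$, where $L/h$ and then $K$ grow slowly enough. Localize at $y$, and put $u=b+Ly$. Translate $x$ and divide it by $e^u$, and replace $S$ by $(S-u)\cap[-h,h]$. The new column satisfies (c) of Lemma \ref{local}. A ball of radius $r=e^{-v}\le1$ has probability $\lesssim r^me^{Z(u-v)-Z(u)}$. This is at most
\begin{equation}\label{frost}
e^{o(h)}r^{m-\gamma}\ \text{ for }r\ge e^{-Kh},\qquad e^{o(h)}r^{m/2+2\delta}\ \text{ for all }r .
\end{equation}
Add to $x$ an independent uniform point of the ball of radius $e^{-Kh}$. Then (a) holds as well.

It remains to check (b). Before the noise is added, the left side of \eqref{polar} is a constant times $\int\Psi(\xi)\,d\xi$, where
\[
\Psi(\xi)=\iint\Omega\big(e^{(s+s')/2}|\xi|\big)\,\hat q_s(\xi)\,\overline{\hat q_{s'}(\xi)}\,ds\,ds' .
\]
The noise multiplies $\Psi(\xi)$ by $1+O((e^{-Kh}|\xi|)^\delta)$. By Plancherel's theorem for radial functions, the kernel $\Omega(e^{(s+s')/2})e^{m(s+s')/4}$ defines a bounded operator on $L^2(\R)$. Hence
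\[
|\Psi(\xi)|\lesssim e^{mh/2}|\xi|^{-m/2}\int_{-h}^h|\hat q_s(\xi)|^2ds .
\]
So the noise changes \eqref{polar} by at most $e^{O(h)-\delta Kh}\,\Ex|x-x'|^{-m/2-\delta}$. The last expectation is $e^{o(h)}$ by \eqref{frost}. Thus (b) holds, and Lemma \ref{local} gives $\gamma\ge m\theta(y)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{column}}
Constants may now depend on $\eps$. Normalize Lebesgue measure so that $|I_0|=1$, and put $G=10mL$. Fix $s_0$ such that \eqref{ind} holds with $s=s_0$ for almost every $s'$. We delete from $E$ the levels above $s_0$. We may assume that $|E_{s_0}|\ge e^{-mL}$.

The first lemma says that the position of $S(x)$ can be read from a coarse approximation of $x$. For integers $0\le j\le s_0$, put $v_j=(s_0+j)/2$.

\begin{lem}\label{predict}
There are sets $Y_j$, each a union of cubes of scale $v_j-2G$, with the following property. Outside a set of measure $O(L^{-2}|E_{s_0}|)$, every $x\in E_{s_0}$ lies in at most $L^4$ of them, and lies in $Y_j$ whenever $|S(x)\cap[j,j+1]|>0$.
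\end{lem}

\begin{proof}
Write $\phi=\one_{E_{s_0}}$, $\phi_u=P_u\phi$ and $v=v_j$. Let $Y_j$ be the union of the cubes of scale $v-2G$ in $I_0$ that contain a point where
\[
\inf_{|u-v|\le1}\sigma_u*\phi_{v-G}\le e^{-G/2}.
\]
For almost every $x$ with $|S(x)\cap[j,j+1]|>0$, \eqref{ind} gives $\sigma_u*\phi(x)=0$ for some $u$ with $|u-v|\le1$. By Lemma \ref{smooth} and Chebyshev's inequality, these points lie in $Y_j$, apart from a set of measure $O(e^{-G})$.

On a cube of scale $v-2G$, the function $\sigma_u*\phi_{v-G}$ varies by $O(e^{-G})$. So the infimum above is $O(e^{-G/2})$ throughout $Y_j$. Outside a set of measure $O(e^{-G})$, the ball of radius $e^{v+1}$ around $x$ lies in a single cube of scale $v+G$. At such a point of $Y_j$, Jensen's inequality gives
\[
\sqrt{\phi_{v+G}}\le M_v\big(\sqrt{\phi_{v+G}}-\sqrt{\phi_{v-G}}\big)+O(e^{-G/4}).
\]

The function $\mathcal E(u)=\int\phi_u\log\phi_u$ is nonincreasing, and for $u\le2d$ it takes values in $[-mL|E_{s_0}|,0]$. Also $\|\sqrt{\phi_u}-\sqrt{\phi_{u'}}\|_2^2\le\mathcal E(u)-\mathcal E(u')$ for $u<u'$. Therefore
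\begin{align*}
|E_{s_0}\cap Y_j|=\int_{Y_j}\phi_{v-2G}
&\le2\int_{Y_j}\phi_{v+G}+2\big\|\sqrt{\phi_{v-2G}}-\sqrt{\phi_{v+G}}\big\|_2^2\\
&\lesssim\mathcal E(v-2G)-\mathcal E(v+G)+e^{-G/2}.
\end{align*}
The sum over $j$ is $O(L^2|E_{s_0}|)$, and Markov's inequality finishes the proof.
\end{proof}

Say that $j$ is \emph{visible} from $x$ if $x\in Y_j$ or $j\ge s_0-2L^5$. We use Section \ref{pb} with $h=L$. Choose $L^9$ independent uniform points in each cell, and let $\Sigma$ be the set of those in $[0,s_0]$. We can fix $\Sigma$ with two properties. First, \eqref{ind} holds for all pairs of distinct points of $\Sigma$. Second, for $x$ outside a set of measure $e^{-L^2/2}$, every cell that contains at least $L^{-7}$ of $S(x)$ meets $\Sigma\cap S(x)$.

Call $x\in E_{s_0}$ \emph{regular} if it lies neither in this exceptional set nor in that of Lemma \ref{predict}. At most $3L^5$ integers are visible from a regular point. We must show that the regular points with $|S(x)|\ge L$ have measure at most $d^{-1-\eps}$.

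A \emph{system} for $x$ is an object of one of the following three kinds. Each has a set of scales and a value.
\begin{itemize}
\item At most $2L^{3/4}$ pins in $\Sigma\cap S(x)$. The scales are $\Lambda=\{\rho(p,p'):p\ne p'\}$, and the value is $\val(\Lambda)$.
\item At most $L^{3/4}$ blocks that are full for $S(x)$. The scales are $\Delta$, and the value is $\val(\Delta)$.
\item An interval $J$ of length $O(L)$, together with an integer $0\le M\le|S(x)\cap J|$. The scales are $J$, and the value is $mM$. We require the endpoints to lie in $\Z\cup(s_0+\Z)$.
\end{itemize}
A system of pins or blocks must lie on one side of $s_0-L^5$, up to $O(1)$.

\begin{lem}\label{plan}
Every regular $x$ with $|S(x)|\ge L$ has $O(1)$ systems whose sets of scales are more than $3G$ apart, and whose total value is at least $(1-\eps/2)mL$.
\end{lem}

\begin{proof}
Let $T$ be the union of the cells that contain at least $L^{-7}$ of $S(x)$. Since $x$ is regular, $|S(x)\setminus T|=o(1)$. Remove cells from $T$, and put $S=S(x)\cap T$, so that
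\[
|S|\le L,\qquad|T+[0,1]|\le mL,
\]
and one of these inequalities is within $2$ of an equality.

Suppose that the second one is. The cells on one side of $s_0-L^5$ account for half of $T+[0,1]$. Apply to them Lemma \ref{sums}(i) and \eqref{pins}, with $\ell=1$. We get a system of pins of value at least $\frac15mL\log m\ge mL$.

Suppose now that $|S|\ge L-2$, and put $\eps'=\eps/10$. Give each interval $J$ of the grid $L\Z$ the weight $|(T+[0,1])\cap J|/L$. Let $\delta>0$ be small in terms of $m$ and $\eps$. For some $1\le i\le1+1/\eps'$, the grid intervals with weight in $[\delta^{i+1},\delta^i)$ contain at most $\eps'L$ of $S$. The \emph{core} consists of the point $s_0-L^5$ and of the at most $m\delta^{-i}$ grid intervals of weight at least $\delta^i$. For some $1\le k\le1+1/\eps'$, the points whose distance from the core is in $(10kG,10(k+1)G]$ carry at most $\eps'L$ of $S$.

Take the closed $10kG$-neighborhood of the core, and fill in its gaps of length at most $20G$. Each component $J$ of the resulting set gives a system, with $M=\lfloor|S\cap J|\rfloor$. We omit it if $M=0$.

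Next consider the cells of $T$ that are farther than $10(k+1)G$ from the core and lie in grid intervals of weight less than $\delta^{i+1}$. Group them according to the gap between the components $J$ in which they lie, counting the two unbounded gaps. Discard the groups that carry less than $\eps'L/(m\delta^{-i}+2)$ of $S$. In all, we have lost at most $3\eps'L+O(1)$ of $S$.

Consider a remaining group, with cells $T'$. Put $S'=S\cap T'$ and $M=|S'|$, and define $\osc_1$ using $S'$. If $\delta$ is small enough, Lemma \ref{sums}(ii) applies to each of the sets $F$ used below.

If $\int\osc_1\le10^{-6}M$, let $F$ be the union of the blocks that are full for $S'$. By \eqref{notfull}, $|F|\ge0.99M$. Then \eqref{blocks} gives a system of blocks of value at least $mM$.

Otherwise take $F=T'+[0,m^{-2}]$ and $F=T'+[0,1]$. By \eqref{thick} and \eqref{pins}, we get a system of pins of value at least
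\[
(1-3m^{-2})(2-m^{-2})\Big(\frac m2-2+\frac{10^{-6}}4\log m\Big)M-o(L)\ge mM .
\]
In both cases the scales lie within $O(1)$ of the convex hull of the group. This gives the required separation.
\end{proof}

\emph{Codes.} List the integers visible from $x$ in decreasing order. Describe each pin, block and interval of Lemma \ref{plan} by the rank of a visible integer $j$, and by its position relative to $j$. We take $j$ within $O(1)$ of a pin or block, and within $O(L)$ of an interval. A pin is specified by its cell and its index among the points of $\Sigma$ in that cell. Record also the integers $M$ and the grouping into systems. The number of resulting \emph{codes} is $\exp(O(L^{3/4}\log L))=e^{o(L)}$.

Fix a code. Let $X$ be the measurable set of regular points for which it describes systems as in Lemma \ref{plan}. It is enough to prove that
\begin{equation}\label{Xbound}
|X|\le e^{-(1-\eps/2)mL+o(L)},
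\end{equation}
because $(1-\eps/2)(1+3\eps)>1+\eps$.

\emph{Episodes.} Cut the scales of each system of pins or blocks at the gaps longer than $3G$. A piece $\Lambda'$ defines the \emph{episode} $[\min\Lambda'-G,\max\Lambda'+G]$, with value $\min(mL,\val(\Lambda'))$. An interval $J$ defines the episode $[\min J-G,\max J]$, with value $\min(mL,mM)$. The episodes of a point $x\in X$ are disjoint and have length at most $L^3$. There are $O(L^{3/2})$ of them, and their total value is at least $(1-\eps/2)mL$.

We claim that two points of $X$ in the same cube of scale $b$ have the same episodes with right endpoint at least $b$, arising from the same pins, blocks or intervals. Consider the half-line of integers $j$ such that $j\ge s_0-2L^5$ or $v_j-2G\ge b$. On it, the two points have the same visible integers, with the same ranks. So it suffices to check that a pair of pins or blocks, or an interval, with a scale at least $b-L^4$ is described by integers on this half-line.

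This is clear for systems of pins or blocks above $s_0-L^5$. For a pair $p,p'$ in a system below $s_0-L^5$, and $j=p+O(1)$, we have
\[
v_j-2G\ge\frac{p+p'}2+\frac{L^5}2-O(L)\ge b .
\]
For an interval described by $j<s_0-2L^5$, we have $v_j-2G\ge j+L^5-2G\ge b$. The claim follows.

\emph{The estimate for one episode.} Let $X'$ be the set of $x\in X$ such that $X$ has density at least $e^{-mL}$ in every dyadic subcube of $I_0$ containing $x$. By considering maximal cubes, we see that $|X\setminus X'|\le e^{-mL}$. Let $[a,b]$ be an episode of a point of $X'$, with value $\kappa$, and let $I$ be the cube of scale $b$ containing this point. Let $Y$ be the union of the cubes of scale $a$ that meet $X'\cap I$. We show that
\begin{equation}\label{episode}
\frac{|Y|}{|I|}\le
\begin{cases}
e^{-\kappa+o(L)}&\text{for an interval},\\
(1+e^{-L})\,e^{-\kappa}&\text{for pins or blocks}.
\end{cases}
\end{equation}

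Normalize so that $|I|=1$. We may assume that $|Y|\ge e^{-mL}$. Choose a cube of $Y$ uniformly, and then a uniform point $x$ of $X$ in that cube. The density $q$ of $x$ satisfies $q\le e^{2mL}$ and $P_aq=\one_Y/|Y|$. By the claim, all points of $X\cap I$ share the episode.

For an interval $J$, apply Proposition \ref{dense} to the column $(x,S(x)\cap J)$. Its conflict is small by \eqref{tiny}, and \eqref{episode} follows.

For blocks, choose one random point of $X$ in each of the $e^{O(L^3)}$ cubes of $Y$. By \eqref{tiny} and \eqref{steinhaus}, with probability $1-o(1)$ the resulting set $X_0$ has no log-distance in the piece $\Delta'$ that defines the episode. We have $Y\subset X_0^{(\min\Delta')}$ and $|X_0^{(\max\Delta')}|\le2$. Now use \eqref{holes}.

For pins, \eqref{ind} gives $\langle\sigma_u*q,q\rangle=0$ for $u\in\Lambda'$. By Lemma \ref{smooth},
\[
\langle\sigma_u*P_aq,P_aq\rangle\lesssim e^{2mL-G}.
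\]
This bound persists if we identify opposite faces of $I$ and convolve on the resulting torus. Take $w$ from Proposition \ref{LP}, multiplied by a constant at most $1$ so that its mass is $e^\kappa-1$. All Fourier coefficients of $\delta_0+w$ are nonnegative. Keeping only the zero frequency, we get
\[
e^\kappa\le\langle(\delta_0+w)*P_aq,P_aq\rangle\le|Y|^{-1}+O(e^{3mL-G}).
\]
This completes the proof of \eqref{episode}.

\emph{Conclusion.} By the claim, the cubes $I$ in which the points of $X'$ begin their highest episode are disjoint. Replace each of them by the corresponding set $Y$. Within these sets, the cubes in which the next episodes begin are again disjoint, and we continue in the same way. Give each retained cube the weight equal to its volume divided by the product of the right sides of \eqref{episode} along its history. By \eqref{episode}, the total weight never increases, so it stays at most $1$. Every point has $O(1)$ interval episodes and $O(L^{3/2})$ others. Hence $|X'|\le e^{-(1-\eps/2)mL+o(L)}$. This proves \eqref{Xbound}, and Theorem \ref{column}. \qed

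\subsection{Proof of Theorem \ref{main}}
The upper bound, with Borel color classes, is Example \ref{coloring}. For the lower bound, take a proper coloring with $k\le d$ colors. By Proposition \ref{measurable}, $I_0\times[0,N]$ is partitioned, up to a null set, into $k$ almost independent sets.

Call $(x,s_0)$ \emph{early} if its own class has measure less than $L$ in $\{x\}\times[0,s_0]$. Summing Theorem \ref{column} over the classes, we see that the proportion of early points is at least $1-L^{-1}-d^{-\eps}$. On each vertical line, the early points of one class have measure at most $L$. Therefore $kL\ge(1-o(1))N$, that is,
\[
k\ge\frac{m-o(1)}{1+3\eps}\cdot\frac d{\log d}.
\]
Finally, let $\eps\to0$. \qed

\section{Examples}\label{examples}

The first example is the higher-dimensional form of the coloring in \cite[Section 3]{Vo}. Its analogue for trees is in \cite{BEHJ}.

\begin{exa}\label{coloring}
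For every $m\ge1$ there is a proper Borel coloring with $(m+o(1))d/\log d$ colors.

Let $b$ be an even integer closest to $(d/\log^2d)^{1/m}$. Divide the slab $b^j\le e^s<b^{j+1}$ into half-open tiles by the hyperplanes
\[
x_l\in\frac{b^j}{2\sqrt m}\Big(\Z+\frac12\Big),\qquad1\le l\le m .
\]
A tile has horizontal diameter $b^j/2$. By \eqref{rho}, it contains no pair at distance $d$ when $d$ is large. Join two tiles if they contain such a pair.

Fix a tile in slab $j$, with horizontal center $x$. Its neighbors in slab $j+i$, where $0\le i\le1+d/\log b$, have projections that meet the ball of radius $2b^{j+1+i/2}$ around $x$. For $i\le2$ there are $O(b^m)$ of them. For each $i\ge3$ there are at most $2^m$, and there is at most one unless the ball meets a dividing hyperplane of that slab.

Since $b$ is even, parallel hyperplanes of the slabs $j+i<j+i'$ are at least $b^{j+i}/(4\sqrt m)$ apart. If both meet the corresponding balls, then $i'\ge2i-3$. So only $O(\log d)$ values of $i$ are exceptional. Thus a tile has at most $d/\log b+O(b^m+\log d)$ neighbors in its own and higher slabs. Color each finite set of tiles greedily from the top down, and use compactness.
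\end{exa}

The second example shows why the proof has to use the additive structure of $(S+S)/2$, and not only its measure.

\begin{exa}\label{lattice}
Let $X$ be the $\delta$-neighborhood of $\Z^m$, which has density $\asymp\delta^m$. Its distances are within $2\delta$ of square roots of integers. So $X$ avoids the distances in $(2\delta,1-2\delta)$, and also those in $[1,1/\delta]$ outside a set of logarithmic measure $O(1)$. The set $D$ of logarithms of these avoided distances has measure $2\log(1/\delta)-O(1)$. Hence the density of $X$ is comparable to $e^{-m|D|/2}$.
\end{exa}

\appendix
\section{From arbitrary colorings to measurable ones}\label{transfer}

Averaging over an amenable group and projecting onto continuous vectors was used for the Euclidean plane in \cite{OAI}. We follow the argument for $\Hy^2$ in \cite[Section 4]{Vo}. The only addition is the choice of a direction $e$.

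\begin{prop}\label{measurable}
If $\Hy^n$ has a proper coloring with $k$ colors, then $\R^m\times[0,N]$ is, up to a null set, a disjoint union of $k$ almost independent sets.
\end{prop}

\begin{proof}
We use the following fact; see \cite{dLG} or \cite[Lemma 6]{Vo}. Let $\pi$ be a possibly discontinuous unitary representation of a metrizable group $A$, and let $\Pi_A$ be the orthogonal projection onto the vectors with continuous orbit. Then $\Pi_Av$ lies in the closed convex hull of $\pi(O)v$, for every neighborhood $O$ of the identity.

The group $\mathcal G=\R^m\rtimes\R_+$ acts simply transitively on the half-space by isometries, and we identify the two. It is solvable, so the compact space of proper $k$-colorings has an invariant Radon probability measure. Write $\pi(x,y)=T(x)D(y)$ for the representation on the corresponding $L^2$ space. Let $v$ be the indicator of the event that the identity has a given color. Then $\langle\pi(g)v,\pi(g')v\rangle=0$ whenever $g$ and $g'$ are at distance $d$. We claim that $\Pi_{\mathcal G}v$ has the same property.

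Suppose not, and put $w=v-\Pi_{\mathcal G}v$. Let $t(y,y')=(2yy'\cosh d-y^2-y'^2)^{1/2}$. The vector $\Pi_{\mathcal G}v$ is nonnegative and continuous, and $\Pi_{\mathcal G}$ commutes with $\pi$. So there are $c>0$, intervals $J,J'$ on whose product $t>0$, and an open set of unit vectors $e$, such that
\begin{equation}\label{neg}
\langle T(t(y,y')e)D(y)w,\,D(y')w\rangle\le-c\qquad(y\in J,\ y'\in J').
\end{equation}
We contradict this by making
\[
\mathcal Bw=\sum_ip_i\,T(t(y_i,y')e)D(y_i)w
\]
arbitrarily small, for suitable convex weights $p_i$, distinct points $y_i\in J$, and $y'\in J'$.

Put $w_1=\Pi_{\R^m}w$. The projections $\Pi_{\R e}$ commute with $\pi$ and with one another. The product of $m$ of them with independent directions is $\Pi_{\R^m}$. So the sum of $\|\Pi_{\R e}(w-w_1)\|^2$ over any set of directions in general position is at most $m-1$. We can therefore fix $e$ in our open set such that $w_2=\Pi_{\R e}(w-w_1)$ is as small as we wish. Then $\mathcal Bw_2$ is small.

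For the group $T(\R e)$, each vector has a spectral measure on the Bohr compactification of $\R$. That of $w-w_1-w_2$ gives no mass to the continuous characters. Split this vector as $w_3+w_4$, where the spectral measure $\mu$ of $w_3$ is singular, and that of $w_4$ is absolutely continuous, with respect to Haar measure.

The dilations act unitarily on the Hilbert space spanned by square roots of measures, where $\langle\sqrt\mu,\sqrt\nu\rangle=\int\sqrt{d\mu\,d\nu}$. By the fact above, $\Pi_{\R_+}\sqrt\mu=\sqrt\nu$ for a positive measure $\nu$. The dilates of $\nu$ vary continuously in total variation, so $\hat\nu$ is continuous on $\R\setminus\{0\}$. A measurable positive definite function agrees almost everywhere with a continuous one. Hence $\nu$ is a multiple of Haar measure plus a measure on the continuous characters. Thus $\nu\perp\mu$, and $\Pi_{\R_+}\sqrt\mu=0$.

Also $\Pi_{\R_+}w_1=0$, since this vector is $\mathcal G$-continuous and orthogonal to the $\mathcal G$-continuous vectors. The regular representation of $\R_+$ on $\ell^2(\R_+)$ has no nonzero continuous vector either.

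Shrink $J$ and $J'$ so that $t$ is nearly constant. Apply the fact to the direct sum of these three representations of $\R_+$. We obtain $p_i$ and $y_i$ for which
\[
\Big\|\sum_ip_iD(y_i)w_1\Big\|,\qquad\Big\|\sum_ip_i\sqrt{\mu_i}\Big\|,\qquad\sum_ip_i^2
\]
are all small, where $\mu_i$ is the spectral measure of $D(y_i)w_3$. Then $\mathcal Bw_1$ is small for all $y'\in J'$, because $w_1$ is continuous under translations. Moreover, $\|\mathcal Bw_3\|\le\|\sum_ip_i\sqrt{\mu_i}\|$.

The off-diagonal terms of $\|\mathcal Bw_4\|^2$ are Fourier coefficients of fixed Haar-integrable functions, at the points $t(y_i,y')-t(y_j,y')$. These points are strictly monotone in $y'$, since $\partial_y\partial_{y'}t=yy't^{-3}\sinh^2d>0$. By the Riemann--Lebesgue lemma, the terms are small for all but finitely many $y'$. This contradicts \eqref{neg}, and proves the claim.

Let $v_1,\dots,v_k$ correspond to the colors, and put $F_l(g)=\pi(g)\Pi_{\mathcal G}v_l$. These maps are continuous into $L^2$, so they have jointly measurable versions. They are nonnegative and have sum $1$. If $g$ and $g'$ are at distance $d$, then $F_l(g)F_l(g')=0$ almost surely. By Fubini's theorem, one sample has these properties for almost all $g$ and almost all such pairs. Assign $g$ to the first $l$ with $F_l(g)>0$.
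\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, \emph{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. \textbf{18} (2009), 3--15.

\bibitem{BLT} B. Bollob\'as, I. Leader and M. Tiba, \emph{Large sumsets from medium-sized subsets}, arXiv:2206.09366.

\bibitem{BEHJ} N. Bousquet, L. Esperet, A. Harutyunyan and R. de Joannis de Verclos, \emph{Exact distance colouring in trees}, Combin. Probab. Comput. \textbf{28} (2019), 177--186.

\bibitem{DG} E. DeCorte and K. Golubev, \emph{Lower bounds for the measurable chromatic number of the hyperbolic plane}, Discrete Comput. Geom. \textbf{62} (2019), 481--496.

\bibitem{dLG} K. de Leeuw and I. Glicksberg, \emph{The decomposition of certain group representations}, J. Analyse Math. \textbf{15} (1965), 135--192.

\bibitem{EGM} S. Eberhard, B. Green and F. Manners, \emph{Sets of integers with no large sum-free subset}, Ann. of Math. \textbf{180} (2014), 621--652.

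\bibitem{FLPZ} J. Fox, S. Luo, H. T. Pham and Y. Zhou, \emph{Small subsets with large sumset: beyond the Cauchy--Davenport bound}, arXiv:2210.07196.

\bibitem{GT} B. Green and T. Tao, \emph{Compressions, convex geometry and the Freiman--Bilu theorem}, Q. J. Math. \textbf{57} (2006), 495--504.

\bibitem{Ka} M. Kahle, \emph{Chromatic number of the hyperbolic plane}, MathOverflow, 2012.

\bibitem{Kl} B. Kloeckner, \emph{Coloring distance graphs: a few answers and many questions}, Geombinatorics \textbf{24} (2015), 117--134.

\bibitem{Mak} E. Makai, \emph{On a monotonic property of certain Sturm--Liouville functions}, Acta Math. Acad. Sci. Hungar. \textbf{3} (1952), 165--172.

\bibitem{Man} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. \textbf{43} (1942), 523--527.

\bibitem{OV} F. M. de Oliveira Filho and F. Vallentin, \emph{Fourier analysis, linear programming, and densities of distance avoiding sets in $\R^n$}, J. Eur. Math. Soc. \textbf{12} (2010), 1417--1428.

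\bibitem{OAI} OpenAI, \emph{The Euclidean plane is not five-colorable}, preprint, September 2026.

\bibitem{PP} H. Parlier and C. Petit, \emph{Chromatic numbers for the hyperbolic plane and discrete analogs}, arXiv:1701.08648.

\bibitem{Sh} X. Shao, \emph{On an almost all version of the Balog--Szemer\'edi--Gowers theorem}, Discrete Anal. 2019, Paper No. 12.

\bibitem{Vo} V. Voronov, \emph{On the chromatic number of the hyperbolic plane}, arXiv:2612.23347.

\end{thebibliography}

\end{document}
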